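\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\begin{document}

\newtheorem{thm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\step}[1]{\bigskip\begin{center}#1\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diam}{\operatorname{diam}}

\begin{center}
\begin{huge}A Finitely Generated Group Can Coarsely Embed Into $\ell_p$ ($p>2$) but Not Into a Hilbert Space\end{huge}
\end{center}

\bigskip

A map $f$ from a metric space $(M,d)$ to a Banach space is a {\sl coarse embedding\/} when
$$\varphi_1(d(x,y))\leq \|f(x)-f(y)\|\leq \varphi_2(d(x,y))\qquad (x,y\in M)$$
for some non-decreasing $\varphi_1,\varphi_2:[0,\infty)\to[0,\infty)$ with $\varphi_1$ unbounded. The space $M$ has {\sl bounded geometry\/} if, for each $r$, its balls of radius $r$ have uniformly bounded cardinality. The basic example is a finitely generated group with a word metric.

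Johnson and Randrianarivony \cite{JR} proved that a Banach space with a normalized symmetric basis satisfying $\liminf n^{-1/2}\|\sum_{i\le n}e_i\|=0$, such as $\ell_p$ for $p>2$, has no coarse embedding into a Hilbert space. Randrianarivony \cite{R} then identified the Banach spaces that have one as those isomorphic to subspaces of $L_0$. Mendel and Naor \cite{MN2} showed, by means of metric cotype, that $\ell_p$ does not coarsely embed into $L_q$ when $p>q\ge2$. None of these arguments produces an obstruction of bounded geometry. It is pointed out in \cite{JR} that no space of bounded geometry was known to coarsely embed into some $\ell_p$, $2<p<\infty$, and not into $\ell_2$. As far as we know this has remained so. Expanders, the groups containing them \cite{Osa}, and the relative expanders of \cite{AT} embed into no $\ell_p$ with $p<\infty$.

We show that such spaces exist, and that they can be taken to be groups.

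\begin{thm}\label{one}
Let $2\le q<\infty$. Suppose that a Banach space $X$ contains a normalized unconditional basic sequence $(e_i)_i$ with
$$\liminf_{n\to\infty}n^{-1/q}\Big\|\sum_{i=1}^n e_i\Big\|=0 .$$
Then there is a finitely generated group which coarsely embeds into $X$ and does not coarsely embed into $L_q$.
\end{thm}

The case $q=2$ contains the theorem of \cite{JR}. For the spaces $\ell_p$ the construction gives a complete answer. Write $I(M)$ for the set of $p\in[1,\infty)$ such that $M$ coarsely embeds into $\ell_p$.

\begin{thm}\label{two}
The sets $I(\Gamma)$, where $\Gamma$ is a finitely generated group, are exactly
$$\emptyset,\qquad [1,\infty),\qquad (q,\infty)\ \ \text{with } 2\le q<\infty,\qquad [q,\infty)\ \ \text{with } 2<q<\infty .$$
\end{thm}

In particular, a single group coarsely embeds into every $\ell_p$ with $p>2$ and not into a Hilbert space. So the theorems of Kasparov and Yu on the Novikov conjectures \cite{KY1,KY2} apply to groups that do not satisfy the hypothesis of Yu's theorem \cite{Y}. By the Maurey--Pisier theorem \cite{MP} and the theorem of Ostrovskii recalled in Step 0, the same group coarsely embeds into every Banach space that fails cotype $r$ for some $r>2$. We do not know whether every Banach space with no coarse embedding into a Hilbert space has a subset of bounded geometry with no such embedding.

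The proof has seven steps. In Steps 1 and 2 we construct $14$-regular graphs which satisfy an inequality modelled on metric cotype \cite{MN2}. An expander selects the direction of motion in a discrete torus, as in the zig-zag product \cite{RVW}. We then pass to a mod $2$ homology cover, as Arzhantseva, Guentner and \v Spakula did in \cite{AGS}. The main point is that the inequality survives in this cover, because squaring kills the characters of a group of exponent $2$ and permutes those of $\Z_3^n$. The passage from $L_2$ to $L_q$ uses Matou\v sek's extrapolation \cite{Ma}. In Step 3 we place the graphs in a group by Osajda's method \cite{Osa}. Steps 4 to 6 embed that group into $X$. The cover used there adapts Roe's cover of a hyperbolic group \cite{Ro}, and the gluing is in the spirit of Dadarlat and Guentner \cite{DG}.

\step{STEP 0: REDUCING TO ONE CONSTRUCTION}

Both theorems follow from the next statement.

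\begin{pr}\label{main}
Let $(n_k)_{k\ge1}$ and $(m_k)_{k\ge1}$ be sequences of integers $\ge2$. There is a finitely generated group $\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] If $2\le q<\infty$ and $m_k^q\le n_k$ for infinitely many $k$, then $\Gamma$ does not coarsely embed into $L_q$.
\item[(b)] Let $(e_i)$ be a normalized unconditional basic sequence in a Banach space $X$. Let $I_k\subset\mathbb N$ be disjoint sets with $|I_k|=2n_k$, and put $b_k=\|\sum_{i\in I_k}e_i\|$. If $\sum_k(b_k/m_k)^{1/2}<\infty$, then $\Gamma$ coarsely embeds into $X$.
\end{enumerate}
\end{pr}

For Theorem \ref{one}, choose integers $N_k\ge 2N_{k-1}$ with $N_1\geq 2^{q+3}$ and $\|\sum_{i\le N_k}e_i\|\le4^{-k}N_k^{1/q}$. Put $n_k=\lfloor N_k/4\rfloor$ and $m_k=\lfloor n_k^{1/q}\rfloor$, and let $I_k$ consist of the last $2n_k$ elements of $\{1,\dots,N_k\}$. By unconditionality $b_k/m_k=O(4^{-k})$, so both (a) and (b) apply.

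For Theorem \ref{two} we use a theorem of Ostrovskii \cite{Ost}: a locally finite metric space coarsely embeds into a Banach space $X$ as soon as its finite subsets do so with common functions $\varphi_1,\varphi_2$. It shows that $\ell_p$ may be replaced by $L_p$ in the definition of $I(\Gamma)$. Now $L_r$ coarsely embeds into $L_p$ for $r\le p$ \cite[Remark 5.10]{MN1}, and $L_2$ is isometric to a subspace of every $L_p$. Hence $I(\Gamma)$ is one of the sets listed.

Conversely, $I(\Z)=[1,\infty)$, and $I(\Gamma)=\emptyset$ if $\Gamma$ contains expanders isometrically \cite{Osa,Ma}. Take $n_k=\lceil2^{kq}\rceil$ in Proposition \ref{main}. In $\ell_p$ we have $b_k=(2n_k)^{1/p}$. So the choice $m_k=2^k$ gives $I(\Gamma)=(q,\infty)$, and for $q>2$ the choice $m_k=k^42^k$ gives $I(\Gamma)=[q,\infty)$.

It remains to prove Proposition \ref{main}.

\step{STEP 1}

We construct the graphs. In this step and the next, integers $n,m\ge2$ are fixed, $\rho=1/(2m^2)$, and $C$ stands for absolute constants. On a finite graph, norms of functions refer to the uniform probability on the vertices, and $\|\nabla f\|_q^q$ is the average of $|f(y)-f(y')|^q$ over the edges $yy'$.

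By \cite{LPS} there are arbitrarily large connected bipartite $14$-regular graphs $Q$ with girth at least $\log_{13}|Q|$ and second eigenvalue at most $2\sqrt{13}$. Take one that is large in terms of $n$ and $m$. Let $J$ be a perfect matching of $Q$, and let $Q_0$ be $Q$ with the edges of $J$ removed. Removing $J$ lowers the spectral gap by at most $2$. So every function $\psi$ on $Q$, with mean $\bar\psi$, satisfies
\begin{equation}\label{gap}
\sum_{uu'\in Q_0}|\psi(u)-\psi(u')|^2\ge 4\sum_u|\psi(u)-\bar\psi|^2 .
\end{equation}
In particular $\diam Q_0\le C\log|Q|$. Orient the edges of $J$, and choose a map $v:J\to\{0,1\}^n$ which takes each value at least $2^{-n-1}|J|$ times.

For $t\in\{m,3m\}$ let $Y_t$ be the graph on $\Z_t^n\times Q$ with the edges
\begin{align*}
(x,u)&\sim(x,u') &&\text{for } uu'\in Q_0,\\
(x,u)&\sim(x+v(e),u') &&\text{for } e=(u,u')\in J.
\end{align*}
It is a covering of $Q$. For $\xi\in\Z_t^n$ put $\chi_\xi(x)=e^{2\pi i\,\xi\cdot x/t}$, and let $|\xi|$ be the number of nonzero coordinates of $\xi$. We check that
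\begin{equation}\label{twist}
\big(1-(1-\rho)^{|\xi|}\big)\|f\|_2^2\le C\|\nabla f\|_2^2\qquad\text{if } f(x,u)=\chi_\xi(x)\psi(u).
\end{equation}
By (\ref{gap}), $\|\psi-\bar\psi\|_2\le C\|\nabla f\|_2$. For $e=(u,u')\in J$ we have
$$|\bar\psi|\,|1-\chi_\xi(v(e))|\le|\psi(u)-\chi_\xi(v(e))\psi(u')|+|\psi(u)-\bar\psi|+|\psi(u')-\bar\psi| .$$
Squaring and averaging over $J$ gives $|\bar\psi|^2\,\E|1-\chi_\xi(v)|^2\le C\|\nabla f\|_2^2$, where now $v$ is uniform on $\{0,1\}^n$. Since $\cos(\pi/3m)\le1-\rho$,
$$\E|1-\chi_\xi(v)|^2\ge2-2\prod_j|\cos(\pi\xi_j/t)|\ge2\big(1-(1-\rho)^{|\xi|}\big).$$
As $\|f\|_2^2=|\bar\psi|^2+\|\psi-\bar\psi\|_2^2$, this proves (\ref{twist}).

The components belonging to different $\xi$ are orthogonal, and so are their gradients. Thus (\ref{gap}) and (\ref{twist}) give $\operatorname{Var}f\le Cm^2\|\nabla f\|_2^2$ for all $f$ on $Y_t$. In particular $Y_t$ is connected.

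Write $\Theta=Y_m$, and let $g$ be its girth, which is at least that of $Q$. Apply the last inequality to the distance from a fibre $\{x\}\times Q$. Each fibre has measure $m^{-n}$, so any two fibres are at distance at most $Cm^{n+1}$. Therefore, when $Q$ is large,
\begin{equation}\label{diam}
\diam\Theta\le2\diam Q_0+Cm^{n+1}\le Cg .
\end{equation}

Let $y\mapsto\bar y$ be the covering $Y_{3m}\to\Theta$ given by reduction mod $m$, and fix a vertex $o$ of $\Theta$. We regard sets of edges of $\Theta$ as chains with coefficients in $\Z_2$. The graph $\Omega$ has as vertices the pairs $(y,z)$, where $y\in Y_{3m}$ and $z$ is a chain with $\partial z=o+\bar y$. We join $(y,z)$ to $(y',z+e)$ whenever $yy'$ is an edge of $Y_{3m}$ lying over $e$.

Two groups act on $\Omega$ by automorphisms. The group $A=\Z_3^n$ acts by $a\cdot(x,u,z)=(x+ma,u,z)$; we call its standard generators $\tau_1,\dots,\tau_n$. The group $H$ of chains with zero boundary acts by translating $z$. Then $\Omega$ is a covering of $\Theta$ with deck group $A\times H$. The quotient $\Omega/H=Y_{3m}$ is connected, and so is $\Omega/A$, which is the mod $2$ homology cover of $\Theta$. Hence the stabilizer of a component of $\Omega$ projects onto both $A$ and $H$. These groups have coprime orders, so $\Omega$ is connected.

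For $w=(y,z)$ and $w'=(y',z')$ let $d_H(w,w')$ be the number of edges in $z+z'$. Clearly $d_H\le d$. We record three properties of $\Omega$.

\begin{enumerate}
\item[(P1)] Distinct points of an $A$-orbit are at distance at least $g$.

Indeed, a geodesic between them projects to a closed path in $\Theta$ without backtracking.

\item[(P2)] If $d_H(w,w')<g$, then some point of the $A$-orbit of $w'$ lies within distance $d_H(w,w')$ of $w$.

Indeed, $z+z'$ is then a forest with boundary $\bar y+\bar y'$, hence a (possibly empty) path from $\bar y$ to $\bar y'$. Its lift starting at $w$ ends at a vertex whose chain is $z'$.

\item[(P3)] The map $\Phi:\Omega\to\ell_\infty^{2n}$ given by
$$\Phi(x,u,z)=\Big(m\cos\frac{2\pi x_j}{3m},\ m\sin\frac{2\pi x_j}{3m}\Big)_{j=1}^n$$
is $3$-Lipschitz and bounded by $m$. It sends distinct points of an $A$-orbit to points at distance at least $m$.
\end{enumerate}

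\step{STEP 2}

The purpose of this step is the following inequality.

\begin{claim}\label{poin}
For $2\le q<\infty$ there is a constant $C_q$, depending only on $q$, such that every $f:\Omega\to\mathbb R$ satisfies
$$\frac1n\sum_{j=1}^n\|f\circ\tau_j-f\|_q^q\le C_q\Big(1+\frac{m^q}{n}\Big)\|\nabla f\|_q^q .$$
\end{claim}

Let $\eta$ be a random element of $A$ whose coordinates are independent with law $\mu(0)=1-2\rho/3$, $\mu(\pm1)=\rho/3$. Put $Pf=\E\,f\circ\eta$. Let $W$ be the operator of the lazy simple random walk on $\Omega$, and let $\Delta=I-W$. Then $0\le\Delta\le I$ and $\langle\Delta f,f\rangle=\frac14\|\nabla f\|_2^2$. The operators $P$ and $\Delta$ are self-adjoint, and they commute with each other and with $A\times H$. We first prove that
\begin{equation}\label{comp}
0\le I-P\le C\Delta\qquad\text{on } L_2(\Omega;\mathbb C).
\end{equation}

It suffices to consider a function $f$ which transforms under $A\times H$ by a single character. Thus $f(aw)=e^{2\pi i\,\theta\cdot a/3}f(w)$ for some $\theta\in\Z_3^n$, and each element of $H$ multiplies $f$ by $\pm1$. We have $Pf=(1-\rho)^{|\theta|}f$.

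Put $F=f^2/|f|$, with $F=0$ where $f=0$. The map $\zeta\mapsto\zeta^2/|\zeta|$ is $2$-Lipschitz on $\mathbb C$, so $\|F\|_2=\|f\|_2$ and $\|\nabla F\|_2\le2\|\nabla f\|_2$. The function $F$ is $H$-invariant, so it is a function on $Y_{3m}$. It transforms under $A$ by the character $2\theta$. Hence it is a sum of functions $\chi_\xi(x)\psi_\xi(u)$ with $\xi\equiv2\theta\pmod 3$, and all these $\xi$ satisfy $|\xi|\ge|\theta|$. By (\ref{twist}),
$$\langle(I-P)f,f\rangle=\big(1-(1-\rho)^{|\theta|}\big)\|F\|_2^2\le C\|\nabla F\|_2^2\le4C\|\nabla f\|_2^2 .$$
This proves (\ref{comp}).

From now on $f$ is real, and $\lesssim$ hides constants that depend only on $q$. Let $a$ be uniform on $A$, and put $f_0=f-\E\,f\circ a$ and $\tilde f=\operatorname{sign}(f_0)|f_0|^{q/2}$. Note that $\|\nabla f_0\|_q\le2\|\nabla f\|_q$. For all $w,w'$,
$$|f_0(w)-f_0(w')|^q\lesssim|\tilde f(w)-\tilde f(w')|^2\lesssim\big(|f_0(w)|+|f_0(w')|\big)^{q-2}|f_0(w)-f_0(w')|^2 .$$
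So (\ref{comp}) and H\"older's inequality give
\begin{equation}\label{maz}
\langle(I-P)\tilde f,\tilde f\rangle\lesssim\|\nabla\tilde f\|_2^2\lesssim\|f_0\|_q^{q-2}\|\nabla f\|_q^2 .
\end{equation}
We have $I-P\ge\rho$ on the orthogonal complement of the $A$-invariant functions. Together with Jensen's inequality this yields
$$\|f_0\|_q^q\le\E\|f_0\circ a-f_0\|_q^q\lesssim\E\|\tilde f\circ a-\tilde f\|_2^2\le\frac2\rho\langle(I-P)\tilde f,\tilde f\rangle .$$
Comparing with (\ref{maz}), we get $\|f_0\|_q\lesssim m\|\nabla f\|_q$. A second use of (\ref{maz}) gives
\begin{equation}\label{noise}
\E\|f\circ\eta-f\|_q^q\lesssim\E\|\tilde f\circ\eta-\tilde f\|_2^2=2\langle(I-P)\tilde f,\tilde f\rangle\lesssim m^{q-2}\|\nabla f\|_q^q .
\end{equation}

The random variables $\zeta_j=\mu(\eta_j-1)/\mu(\eta_j)-1$ are independent, and they satisfy $\E\zeta_j=0$, $\E|\zeta_j|\le2$ and $\E\zeta_j^2\le3/\rho$. So the operator $h\mapsto(\E\,h\zeta_j)_j$ has norm at most $(3/\rho)^{1/2}$ from $L_2$ to $\ell_2^n$, and at most $2$ from $L_\infty$ to $\ell_\infty^n$. By the Riesz--Thorin theorem, $\sum_j|\E\,h\zeta_j|^q\lesssim m^2\,\E|h|^q$. Since
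$$Pf(\tau_jw)-Pf(w)=\E\big[(f(\eta w)-f(w))\,\zeta_j\big],$$
we deduce from (\ref{noise}) that
\begin{equation}\label{low}
\sum_{j=1}^n\|(Pf)\circ\tau_j-Pf\|_q^q\lesssim m^q\|\nabla f\|_q^q .
\end{equation}

Finally let $r=\lceil q\rceil$, and let $t\ge0$ be an integer. By (\ref{comp}) and simultaneous diagonalization, the norm of $(I-P)^rW^t$ on $L_2$ is at most
$$\sup_{0\le s\le1}(Cs)^r(1-s)^t\lesssim(t+1)^{-r}.$$
Its norm on $L_\infty$ is at most $2^r$. By interpolation its norm on $L_q$ is $\lesssim(t+1)^{-2}$. Also $\|\Delta f\|_q\le\|\nabla f\|_q$. Therefore
\begin{equation}\label{high}
\|(I-P)^rf\|_q=\Big\|\sum_{t\ge0}(I-P)^rW^t\Delta f\Big\|_q\lesssim\|\nabla f\|_q .
\end{equation}
Write $f=(I-P)^rf+Pf_1$, where $f_1=\sum_{i=0}^{r-1}(I-P)^if$. Since $P$ is an average of graph automorphisms, $\|\nabla f_1\|_q\le2^r\|\nabla f\|_q$. Claim \ref{poin} follows from (\ref{high}) and from (\ref{low}) applied to $f_1$.

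\step{STEP 3}

We now define $\Gamma$ and prove part (a) of Proposition \ref{main}. Put $\lambda=1/100$.

Choose inductively graphs $\Theta_k$ and $\Omega_k$ as in Step 1, with parameters $n_k,m_k$. Let $g_k$ be the girth of $\Theta_k$, and let $g_0=0$. At stage $k$ put
$$\delta_k=k+\sum_{l<k}\diam\Omega_l,\qquad s_k=\delta_k^{\delta_k},$$
and take $Q$ so large that
\begin{equation}\label{lac}
g_k\ge g_{k-1}+3000\,(s_k^3+m_k).
\end{equation}

The graphs $\Theta_k$ have bounded degree, the ratios $\diam\Theta_k/g_k$ are bounded by (\ref{diam}), and $1<\lfloor\lambda g_k\rfloor<\lfloor\lambda g_{k+1}\rfloor$. Under these hypotheses Osajda \cite[Theorem 2.7]{Osa} proves that the edges of $\bigsqcup_k\Theta_k$ can be oriented and labelled by a finite set $S$ so that the following holds. Paths without backtracking read reduced words, and the word read on such a path of length at least $\lambda g_k$ in $\Theta_k$ is read on no other path of $\bigsqcup_l\Theta_l$.

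Pull the labelling back to the graphs $\Omega_k$, and let
$$\Gamma=\langle\, S\mid\text{the words read on closed paths in the }\Omega_k\,\rangle .$$
We identify $\Gamma$ with its Cayley graph and write $|x|=d(1,x)$.

A {\sl piece\/} is a path without backtracking whose label occurs at two places of $\bigsqcup_k\Omega_k$ not related by a label-preserving automorphism. Suppose that a path without backtracking in $\Omega_k$ has length at least $\lambda g_k$. Any path with the same label has the same projection to $\Theta_k$, so the two paths differ by a deck transformation. Hence pieces in $\Omega_k$ are shorter than $\lambda g_k$, while cycles in $\Omega_k$ have length at least $g_k$. This is the graphical small cancellation condition $Gr'(\lambda)$. We use three standard facts, all of which are stated in \cite[Section 2]{GS}.

\begin{enumerate}
\item[(S1)] Every label-preserving map $\Omega_k\to\Gamma$ is an isometric embedding, and its image is convex.
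\item[(S2)] (Gruber \cite{Gr}.) Every closed path in $\Gamma$ bounds a van Kampen diagram whose faces are labelled by simple cycles of the $\Omega_k$ and whose interior arcs are pieces.
\item[(S3)] (Strebel \cite{St}.) Consider a diagram homeomorphic to a disc, in which each interior face has at least seven arcs, and whose boundary is divided into two reduced paths, called its sides. Suppose that each face having only one exterior arc, that arc being contained in a side, has at least four interior arcs. Then the boundary of every face consists of a subpath of each side and at most two interior arcs.
\end{enumerate}

An image $R$ as in (S1) will be called a {\sl relator of type $k$}, and we write $g(R)=g_k$. For each such $R$ we fix one identification with $\Omega_k$. The argument above about pieces also shows:

\begin{enumerate}
\item[(S4)] A path without backtracking which lies in two distinct relators $R,R'$ is shorter than $\lambda\min(g(R),g(R'))$.
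\end{enumerate}

To prove (a), suppose that $F:\Gamma\to L_q$ is a coarse embedding and that $m_k^q\le n_k$. Apply Claim \ref{poin} to the scalar functions $w\mapsto F(w)(\omega)$ on a relator of type $k$, and integrate in $\omega$. We obtain $w$ and $j$ with
$$\|F(\tau_jw)-F(w)\|^q\le2C_q\,\varphi_2(1)^q .$$
By (P1) and (S1), $d(\tau_jw,w)\ge g_k$. So $\varphi_1(g_k)$ is bounded along infinitely many $k$, which is impossible.

\step{STEP 4}

For part (b) we need information about geodesics in $\Gamma$. Below, a {\sl cell\/} is a simple cycle $\Pi$ contained in a relator, and $|\Pi|$ is its length. Call a simple path {\sl taut\/} if each of its subpaths which runs along a cell $\Pi$ has length at most $\frac35|\Pi|$. Geodesics are taut.

\begin{claim}\label{ladder}
Let $\sigma,\sigma'$ be taut paths with the same endpoints, and let $e$ be an edge of $\sigma$ that is not on $\sigma'$. Then some cell $\Pi$ contains a subpath $\sigma_\Pi$ of $\sigma$ through $e$ and a subpath of $\sigma'$, both of length at least $|\Pi|/3$.
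\end{claim}

Take a diagram as in (S2) bounded by $\sigma$ and $\sigma'$. Both paths are simple, so each cut vertex of the diagram is visited once by each of them. Hence the diagram is a chain of discs and of edges common to the two paths, and each disc is bounded by a subpath of $\sigma$ and a subpath of $\sigma'$. An interior arc of a face $\Pi$ is shorter than $\lambda|\Pi|$. Together with tautness, this shows that (S3) applies to each disc. The face $\Pi$ containing $e$ therefore meets each side in a subpath of length at least $(1-\frac35-2\lambda)|\Pi|\ge|\Pi|/3$.

\begin{claim}\label{proj}
Let $R$ be a relator. Let $\alpha$ and $\alpha'$ be geodesics from $y$ to $u$ and from $y'$ to $u'$, which meet $R$ exactly in their last vertices $u$ and $u'$.
\begin{enumerate}
\item[(i)] If $y=y'$, then $d(u,u')<\lambda g(R)$.
\item[(ii)] If $d(u,u')\ge3\lambda g(R)$, then every geodesic $\gamma$ from $y$ to $y'$ meets $R$ in a subpath whose endpoints are within $\lambda g(R)$ of $u$ and $u'$ respectively.
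\end{enumerate}
\end{claim}

Let $\beta\subset R$ be a geodesic from $u$ to $u'$. By (S4), if a cell $\Pi$ is not contained in $R$, then
\begin{equation}\label{short}
\text{a subpath of $\beta$ along $\Pi$ is shorter than }\lambda\min(g(R),|\Pi|).
\end{equation}
The simple path $\sigma=\alpha\beta$ is taut. Indeed, a subpath along a cell of $R$ lies in $\beta$, and a subpath along any other cell $\Pi$ has length at most $(\frac12+\lambda)|\Pi|$.

For (i), suppose $u\ne u'$, and apply Claim \ref{ladder} to $\sigma$, $\alpha'$ and the last edge of $\beta$. The resulting cell $\Pi$ contains an edge of $\alpha'$, so it is not contained in $R$. By (\ref{short}), $\sigma_\Pi$ is too long to lie inside $\beta$. Hence it contains all of $\beta$, and (\ref{short}) gives (i).

For (ii), note that $\alpha$ and $\alpha'$ are disjoint, by (i). So $\sigma=\alpha\beta\alpha'^{-1}$ is simple. By (\ref{short}), a cell not contained in $R$ cannot contain all of $\beta$, so $\sigma$ is taut for the same reason as before. Let $e$ be a middle edge of $\beta$. If $e$ is not on $\gamma$, let $\Pi$ be the cell given by Claim \ref{ladder}. If $\Pi$ were not contained in $R$, then by (\ref{short}) the path $\sigma_\Pi$ would reach neither end of $\beta$, and so it would be shorter than $\lambda|\Pi|$. Hence $\Pi\subset R$. In either case $\gamma$ meets $R$, and by convexity it does so in a subpath. Applying (i) at $y$ and at $y'$ finishes the proof.

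\medskip

We single out the part of a relator that is far from the identity. Put
\begin{align*}
D(R)&=\{x\in R:\ |x|\ge d(1,R)+g(R)/10\},\\
D'(R)&=\{x\in R:\ |x|\ge d(1,R)+g(R)/4\}.
\end{align*}

\begin{claim}\label{sep}
If $R\neq R'$, $x\in D(R)$ and $y\in D(R')$, then
$$d(x,y)>\lambda\min(g(R),g(R')).$$
\end{claim}

Suppose that $g=g(R)\le g(R')$ and $d(x,y)\le\lambda g$. Let $u$ be a point of $R$ nearest to $1$, and let $u'$ be the first vertex in $R$ of a geodesic from $y$ to $x$. Then $d(u,u')\ge|u'|-|u|\ge9\lambda g$. Let $\gamma$ be a geodesic from $1$ to $y$. By Claim \ref{proj}(ii), $\gamma$ has a subpath in $R$ of length at least $7\lambda g$ which ends within $2\lambda g$ of $y$. By Claim \ref{proj}(i), $\gamma$ enters $R'$ at distance at most $d(1,R')+\lambda g(R')$ from $1$. So it ends with a subpath in $R'$ of length at least $9\lambda g$. The two subpaths overlap in length at least $5\lambda g$, contradicting (S4).

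\begin{claim}\label{fellow}
Fix $k$ and write $s=s_k$. Suppose that $d(x,x')\le2s$, and that $d(x,D'(R))>14s$ for every relator $R$ of type at least $k$. Let $z$ and $z'$ lie on geodesics $\gamma$ and $\gamma'$ from $1$ to $x$ and $x'$ respectively. If $|z|=|z'|$ and $13s<|x|-|z|\le14s$, then $d(z,z')\le2\delta_k$.
\end{claim}

Give the edges of $\gamma$ weight $2/3$ and all other edges weight $1$. Let $\sigma$ be a path of least weight from $1$ to $x'$. It is simple. If a subpath of length $l$ runs along a cell $\Pi$, then comparison with the rest of $\Pi$ gives $\frac23l\le|\Pi|-l$. So $\sigma$ is taut.

Let $w$ be the last vertex of $\sigma$ on $\gamma$. No path from $1$ to $w$ weighs less than $\frac23|w|$, so we may assume that $\sigma$ follows $\gamma$ up to $w$. Let $l$ be the length of the rest of $\sigma$, and let $t=d(w,x)$. Minimality gives $l\le\frac23t+2s$, and the triangle inequality gives $t\le l+2s$. Hence $t\le12s$ and $l\le10s$. It follows that $z$ precedes $w$ on $\sigma$, and that $\sigma$ has at most $24s$ edges after $z$.

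Let $e$ be the edge of $\sigma$ leaving $z$. If $e$ is on $\gamma'$, then $z=z'$. Otherwise Claim \ref{ladder} gives a cell $\Pi$, lying in some relator $R$. Suppose that $R$ has type at least $k$. Then at least $g(R)/3-24s\ge g(R)/4$ edges of $\sigma_\Pi$ precede $z$, by (\ref{lac}). These edges lie on $\gamma$, so $z\in D'(R)$, which contradicts $d(x,z)\le14s$. Thus $R$ has type less than $k$, and $\diam R\le\delta_k$. The geodesic $\gamma'$ meets $R$ at some vertex $y$. Then $d(z,y)\le\delta_k$ and $d(y,z')=\big||y|-|z|\big|\le\delta_k$, as required.

\step{STEP 5}

We construct maps into Hilbert space which separate all distant pairs of points, apart from pairs close to an $A$-orbit.

\begin{claim}\label{hilb}
There are numbers $\varepsilon_k>0$ with $\sum_k\varepsilon_k<\infty$, numbers $L_k<\infty$, and $\varepsilon_k$-Lipschitz maps $\Psi_k:\Gamma\to\ell_2$ with the following property. If $\|\Psi_k(x)-\Psi_k(y)\|\le\frac12$, then there are $x',y'$ with $d(x,x')\le L_k$ and $d(y,y')\le L_k$ such that either $x'=y'$, or $x'$ and $y'$ are distinct points of some $D(R)$ lying in the same $A$-orbit of $R$.
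\end{claim}

Fix $k$ and write $s=s_k$. We cover $\Gamma$ by three kinds of sets.
\begin{itemize}
\item For each relator $R$ of type at least $k$ with $D'(R)\neq\emptyset$, the set
$$V_R=\{x:\ d(x,D'(R))\le14s\}.$$
\item For each $z\in\Gamma$ with $|z|$ divisible by $s$, the set $V_z$ of those $x\notin\bigcup_RV_R$ for which $13s<|x|-|z|\le14s$ and $z$ lies on a geodesic from $1$ to $x$.
\item The ball of radius $13s$ about $1$.
\end{itemize}
Let $(V_i)_i$ be the family of the nonempty ones among these sets.

Consider a ball of radius $s$, with centre $y$. It meets at most one $V_R$, by Claim \ref{sep} and because $30s\le\lambda g_k$. If it meets $V_z$, then $|y|-15s\le|z|<|y|-12s$, which leaves three values for $|z|$. For each value, the possible points $z$ are within $2\delta_k$ of one another, by Claim \ref{fellow}. So the ball meets at most
$$N=5\,(2|S|+1)^{2\delta_k}$$
of the sets $V_i$. Hence at each point at most $N$ of the functions
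$$\kappa_i(x)=\max\{0,\,1-d(x,V_i)/s\}$$
are nonzero.

For a relator $R$ of type at least $k$, choose unit vectors $G_R(w)$, $w\in R$, in a Euclidean space so that
$$\langle G_R(w),G_R(w')\rangle=\exp\big(-d_H(w,w')/s^3\big).$$
To do so, take two unit vectors with inner product $e^{-1/s^3}$, and form the tensor product having one factor for each edge, chosen according to whether that edge belongs to the chain of $w$. Then $\|G_R(w)-G_R(w')\|^2\le2d(w,w')/s^3$.

Let $\pi_R(x)$ be a point of $D'(R)$ nearest to $x$. Put $U_i(x)=G_R(\pi_R(x))$ if $V_i=V_R$, and $U_i(x)=1\in\mathbb R$ for the other sets. Define, in the Hilbertian direct sum,
$$\Psi_k(x)=\big(\kappa_i(x)\,U_i(x)\big)_i .$$

Let $x$ and $y$ be adjacent. If $\kappa_R$ is nonzero at one of them, then both are within $15s$ of $D'(R)$. So $d(\pi_R(x),\pi_R(y))\le31s$, and $\|U_R(x)-U_R(y)\|\le8/s$. Thus at most $2N$ coordinates of $\Psi_k(x)$ and $\Psi_k(y)$ differ, each by at most $9/s$. The Lipschitz constant of $\Psi_k$ is therefore at most
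$$\varepsilon_k=\frac{9\sqrt{2N}}{s}\le30\Big(\frac{2|S|+1}{\delta_k}\Big)^{\delta_k}.$$
This is summable because $\delta_k\ge k$.

Now suppose that $\|\Psi_k(x)-\Psi_k(y)\|\le\frac12$, and choose $i$ with $x\in V_i$. Then $\|U_i(x)-\kappa_i(y)U_i(y)\|\le\frac12$. Hence $\kappa_i(y)>0$ and $\langle U_i(x),U_i(y)\rangle\ge\frac12$. If $V_i$ is of the second or third kind, then $d(x,y)\le29s$, and we take $x'=y'=x$.

If $V_i=V_R$, put $y'=\pi_R(y)$. Then $d_H(\pi_R(x),y')\le s^3<g(R)$. By (P2) there is a point $x'$ in the $A$-orbit of $y'$ with $d(x',\pi_R(x))\le s^3$. Since $s^3\le g(R)/10$, both $x'$ and $y'$ belong to $D(R)$. So Claim \ref{hilb} holds with $L_k=s^3+29s$.

\step{STEP 6}

We can now prove part (b). Fix $k$. On each set $D(R)$ with $R$ of type $k$ we have the map $\Phi$ of (P3). By Claim \ref{sep} and (\ref{lac}), these sets are at distance more than $2m_k$ from one another. So together the maps define a $3$-Lipschitz map from the union of the sets into $\ell_\infty^{2n_k}$. Extend it coordinate by coordinate to a $3$-Lipschitz map
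$$\Phi_k:\Gamma\to\ell_\infty^{2n_k}=\ell_\infty(I_k).$$

Let $T_k:\ell_\infty(I_k)\to X$ send $(a_i)$ to $\sum_{i\in I_k}a_ie_i$. Let $K$ be a constant such that $\|\sum a_ie_i\|\le K\|\sum a_i'e_i\|$ whenever $|a_i|\le|a_i'|$ for all $i$. Then $\|T_k\|\le Kb_k$. Define $F=(F_1,F_2):\Gamma\to X\oplus\ell_2$ by
$$F_1(x)=\sum_k\frac{T_k\big(\Phi_k(x)-\Phi_k(1)\big)}{(b_km_k)^{1/2}},\qquad F_2(x)=\bigoplus_k\frac{\Psi_k(x)-\Psi_k(1)}{\varepsilon_k^{1/2}} .$$
Both series converge, and $F$ is Lipschitz with constant at most
$$L=3K\sum_k(b_k/m_k)^{1/2}+\Big(\sum_k\varepsilon_k\Big)^{1/2}<\infty .$$

Let $r>0$, and choose $k$ with $r\varepsilon_k^{1/2}\le\frac12$. Suppose that $\|F(x)-F(y)\|\le r$. Then $\|\Psi_k(x)-\Psi_k(y)\|\le\frac12$, so Claim \ref{hilb} provides points $x'$ and $y'$. If $x'=y'$, then $d(x,y)\le2L_k$. Otherwise they are distinct points of one $A$-orbit in some $D(R)$, where $R$ has type $l$, say. By (P3) and unconditionality,
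$$K^{-1}(m_l/b_l)^{1/2}\le\|F_1(x')-F_1(y')\|\le r+2LL_k .$$
Since $m_l/b_l\to\infty$, this bounds $l$ in terms of $r$. Also $d(x,y)\le2L_k+\diam\Omega_l$. In both cases $d(x,y)$ is bounded in terms of $r$ alone, so $F$ is a coarse embedding of $\Gamma$ into $X\oplus\ell_2$.

It remains to remove the summand $\ell_2$. For each finite dimensional subspace $E\subset X$ there is a subspace $X_0\subset X$ of finite codimension with $\|e+x\|\ge\frac12\|e\|$ for $e\in E$ and $x\in X_0$. By Dvoretzky's theorem, $X_0$ contains $2$-isomorphic copies of all Euclidean spaces. So the finite dimensional subspaces of $X\oplus\ell_2$ embed into $X$ with uniformly bounded distortion. The finite subsets of $\Gamma$ therefore coarsely embed into $X$ with common functions $\varphi_1,\varphi_2$, and Ostrovskii's theorem gives a coarse embedding of $\Gamma$ into $X$. This proves Proposition \ref{main}, and with it Theorems \ref{one} and \ref{two}.

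\end{document}
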